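\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathbf A}
\newcommand{\Sr}{\mathcal S}
\newcommand{\nb}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Energy-critical NLS with Wiener randomized data]{Almost sure global well-posedness of the energy-critical NLS, with the sharp regularity in high dimensions}
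\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy-critical nonlinear Schr\"odinger equation on $\R^d$ with Wiener randomized data in $H^s$, $s<1$, under no symmetry assumption. In the defocusing case we prove almost sure global well-posedness, with a nonlinear part of finite energy, for $s>\frac12$ when $d=5,6$, for $s>\frac{d-4}{d-2}$ when $d\ge7$, and for $s>\frac56$ when $d=4$. The earlier thresholds for $d=5,6$ were $\frac{63}{68}$ and $\frac{20}{23}$. A counterexample shows that our range is optimal, up to the endpoint, for every $d\ge6$. For data of finite variance, we also prove almost sure global existence and scattering for all $s>0$ and $d\ge3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear Schr\"odinger equations}
This paper concerns the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
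i\dt u+\Delta u=\pm\N(u),\qquad \N(u)=|u|^{p-1}u,\qquad p=\tfrac{d+2}{d-2},
\end{equation}
on $\R^d$, $d\ge3$, understood in the Duhamel sense. Its scaling leaves the $\dot H^1$-norm unchanged. The equation is locally well-posed in $H^1$ \cite{CW}, and globally so in the defocusing case (the $+$ sign) \cite{CKSTT,RV,V}. It is ill-posed in $H^s$ for $s<1$ \cite{CCT}.

Below $H^1$, one can still construct solutions for random data. Fix $\psi\in C_c^\infty(\R^d)$, supported in $[-1,1]^d$, with $\sum_{n\in\Z^d}\psi(\cdot-n)=1$. The Wiener randomization \cite{ZF,LM,BOP1} of $\phi\in H^s(\R^d)$ is
\begin{equation}\label{rand}
\phi^\omega=\sum_{n\in\Z^d}g_n(\omega)\phi_n,\qquad \phi_n=\psi(D-n)\phi.
\end{equation}
Here the real and imaginary parts of the $g_n$ are independent mean zero random variables $X$ satisfying $\mathbb E e^{\lambda X}\le e^{c\lambda^2}$ for all $\lambda\in\R$, with a common $c$. We write $S(t)=e^{it\Delta}$ and $z=S(t)\phi^\omega$, and look for solutions with $u|_{t=0}=\phi^\omega$ in the class
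\begin{equation}\label{class}
S(t)\phi^\omega+C(I;H^1(\R^d)).
\end{equation}

For $d=4$, local solutions of this form were constructed by B\'enyi, Oh, and Pocovnicu \cite{BOP2} for $s>\frac35$ and by Dodson, L\"uhrmann, and Mendelson \cite{DLM} for $s>\frac13$. Oh, Okamoto, and Pocovnicu \cite{OOP} treated the non-algebraic cases $d=5,6$ for $s>1-\frac1d$. See \cite{Luo} for non-algebraic nonlinearities on tori. Set
\[
s_*=s_*(d)=\begin{cases}\frac56,&d=4,\\[2pt] \frac12,&d=5,\\[2pt] \frac{d-4}{d-2},&d\ge6.\end{cases}
\]
Note that $s_*(6)=\frac12$.

\begin{theorem}\label{THM:LWP}
Let $d\ge5$, $s_*<s<1$, and $\phi\in H^s(\R^d)$. Almost surely, there is $T_\omega>0$ such that \eqref{NLS}, with either sign, has a unique solution with data $\phi^\omega$ in the class \eqref{class} on $I=[-T_\omega,T_\omega]$.
\end{theorem}

\subsection{Almost sure global well-posedness in the defocusing case}
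The global result in \cite{OOP} requires $s>\frac{63}{68}$ for $d=5$ and $s>\frac{20}{23}$ for $d=6$. For $d=4$, global existence was obtained in \cite{BOP2} conditionally on an energy bound. For \emph{radial} $\phi$, global existence and scattering were proved by Killip, Murphy, and Vi\c{s}an \cite{KMV} for $s>\frac56$, and in \cite{DLM} for $s>\frac12$.

The later non-radial results known to us replace \eqref{rand} by a finer randomization. Spitz \cite{Sp} ($d=4$) and Marsden \cite{Ma} ($d>6$) randomize also in physical space and in the angular variable. Shen, Soffer, and Wu \cite{SSW2} ($d=3,4$) use frequency cubes that shrink at high frequencies. Our main theorem is for \eqref{rand} itself.

\begin{theorem}\label{THM:GWP}
Let $d\ge4$, $s_*<s<1$, and $\phi\in H^s(\R^d)$. Almost surely, the defocusing equation \eqref{NLS} has a unique global solution with data $\phi^\omega$ in the class $S(t)\phi^\omega+C(\R;H^1(\R^d))$.
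\end{theorem}

As in \cite{BOP2,OOP}, we bound the energy of $v=u-z$ and then apply perturbation theory. The energy increment is governed by $\||u|^{p-1}\nb z\|_{L^2_{t,x}}^2$, and this quantity has to be estimated by at most one power of the energy $E$. In \cite{OOP} this is done with the bilinear Strichartz estimate, whose cost in powers of $E$ dictates the thresholds. We use local conservation laws instead.

We dominate the square of the part of $z$ at frequency $N$ by bumps of unit size moving with speed $\sim N$. By the continuity equation, the time integral of the mass of $v$ in one bump is $O(E/N)$. This suffices when $d\ge6$, since then $2(p-1)\le2$. For $d=4,5$, higher powers of $v$ appear. The new observation there is that $v$ is \emph{localized in space}: for each $R\ge1$, its mass outside $O(R)$ balls of radius $R$ is $O(E/R^2)$, after an explicit corrector is removed when $d=5$. A bump spends only time $O(R^2/N)$ in these balls.

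Several ideas come from earlier work. Bringmann \cite{Br} combined wave packets with flux estimates for the wave equation with random data. One-directional weights appear in the bilinear virial identities of Planchon and Vega \cite{PV}. The joint use of energy and Morawetz estimates for random NLS is due to \cite{KMV,DLM}, and we work with smooth approximations as in \cite{OP}.

\subsection{Sharpness, and data of finite variance}

\begin{theorem}\label{THM:sharp}
Let $d\ge4$ and $s<\max\big(\frac{d-2}{d+2},\frac{d-4}{d-2}\big)$. Suppose that the $g_n$ are identically distributed and $P(g_0=0)=0$. Then there is $\phi\in H^s(\R^d)$ such that, almost surely, \eqref{NLS} has no solution with data $\phi^\omega$ in $S(t)\phi^\omega+L^\infty([0,T];H^1)$ for any $T>0$. When $d\le6$, one can take $x\phi\in L^2$.
\end{theorem}

Thus Theorems \ref{THM:LWP} and \ref{THM:GWP} are optimal for $d\ge6$ up to the endpoint. So is the local result of \cite{DLM} for $d=4$, within the class \eqref{class}. For $d\le6$ the obstruction is the self-interaction of a wave packet, as in the example for the first cubic iterate in \cite{SSW1}. For $d\ge7$ it is the passage of a fast packet through a slowly decaying background.

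If one leaves the class \eqref{class} and assumes spatial decay, every positive regularity can be reached.

\begin{theorem}\label{THM:var}
Let $d\ge3$, $0<s<1$, and $\phi\in H^s(\R^d)$ with $x\phi\in L^2$. Put $q=\frac{2d}{(d-2)s}$ and $\rho=\frac{2d^2}{(d-2)(d-2s)}$. Almost surely, the defocusing equation \eqref{NLS} has a unique solution $u\in C(\R;H^s)\cap L^q(\R;L^\rho)$ with data $\phi^\omega$, and $S(-t)u(t)$ converges in $H^s$ as $t\to\pm\infty$.
\end{theorem}

The local part of this statement rests on the dispersive-estimate method of Pocovnicu and Wang \cite{PW}, and we claim no novelty for it. The global part uses the pseudo-conformal transformation; compare \cite{BC}.

\begin{remark}
We do not settle the endpoint $s=s_*$, or the ranges $\frac37\le s\le\frac12$ for $d=5$ and $\frac13\le s\le\frac56$ for $d=4$. Without the assumption $x\phi\in L^2$, we prove neither scattering nor global existence in a larger class below $s_*$.
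\end{remark}

Sections \ref{SEC:prob} and \ref{SEC:det} contain the probabilistic and deterministic tools. The main estimate is proved in Section \ref{SEC:nonlin}, and the four theorems in Sections \ref{SEC:LWP}--\ref{SEC:var}. By time reversal, it is enough to treat $t\ge0$.

\section{Probabilistic lemmas}\label{SEC:prob}

The following facts are standard \cite{BT,BOP1}.

\begin{lemma}\label{LEM:prob}
Let $2\le q,r<\infty$. Then $\|\sum c_ng_n\|_{L^q(\Omega)}\les_q\|c\|_{\ell^2}$. If $\phi\in H^s$, then almost surely $\phi^\omega\in H^s$ and $z\in L^q([0,T];W^{s,r})$ for all $T>0$.
\end{lemma}

For dyadic $N\ge2$, let $\Lambda_N=\{n\in\Z^d:N/2<|n|\le N\}$, and let $\Lambda_1=\{|n|\le1\}$. For $n,k\in\Z^d$, set
\[
z_N=\sum_{n\in\Lambda_N}g_nS(t)\phi_n,\qquad w_{n,k}(t,x)=\jb{x-k-2nt}^{-2d}.
\]

\begin{lemma}\label{LEM:packet}
Let $\phi\in H^s$, $\sigma<s$, and $T\in\mathbb N$. Almost surely, there are $C_\omega<\infty$ and numbers $c_{n,k}\ge0$ such that, for all $N$ and on $[0,T]\times\R^d$,
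\begin{equation}\label{packet}
|z_N|^2+N^{-2}|\nb z_N|^2\le\sum_{n\in\Lambda_N}\sum_kc_{n,k}w_{n,k},\qquad
\sum_{n\in\Lambda_N}\sum_kc_{n,k}\le C_\omega N^{-2\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $m_{n,k}=\|\phi_n\|^2_{L^2(k+[0,1)^d)}$, and put
\[
\Theta_N=\sum_{n\in\Lambda_N}\sum_km_{n,k}\jb{x-k-2nt}^{-2d-1},\qquad Z_N=(z_N,N^{-1}\nb z_N).
\]
We may assume $\Theta_N>0$, since otherwise $z_N=0$. On functions with frequencies in $n+[-1,1]^d$, $n\in\Lambda_N$, the operator $\dt^j\partial_x^\alpha S(t)$ is given by a convolution kernel of size $O_T(N^{2j+|\alpha|}\jb{x-2nt}^{-2d-1})$. The Cauchy--Schwarz inequality and Lemma \ref{LEM:prob} therefore give
\[
\big\||Z_N(t,x)|+N^{-2}|\nb_{t,x}Z_N(t,x)|\big\|_{L^{2q}(\Omega)}\les_q\Theta_N(t,x)^{1/2}.
\]
Partition $[0,T]\times\R^d$ into cubes $D$ of side $N^{-2}$. On each $D$, the weights $\jb{x-k-2nt}$ and $\Theta_N$ vary by a bounded factor. For $q>d+1$, the rescaled Sobolev embedding $W^{1,2q}(D)\subset L^\infty(D)$ yields $\mathbb E\sup_D(|Z_N|^2/\Theta_N)^q\les_q1$. Define
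\[
Y_{n,k}=\sup_{t,x}\jb{x-k-2nt}^{-1}\frac{|Z_N|^2}{\Theta_N},\qquad c_{n,k}=Y_{n,k}m_{n,k}.
\]
The first bound in \eqref{packet} follows by writing $|Z_N|^2=(|Z_N|^2/\Theta_N)\Theta_N$. Summing over $D$ gives $\mathbb EY_{n,k}^q\les_qN^{2(d+1)}$. Hence, for large $q$,
\[
\mathbb E\sum_NN^{2\sigma}\sum_{n\in\Lambda_N}\sum_kc_{n,k}\les\sum_NN^{2\sigma-2s+2(d+1)/q}\|\phi\|_{H^s}^2<\infty.\qedhere
\]
\end{proof}

\section{Deterministic lemmas}\label{SEC:det}

We freely use the Strichartz estimates, including the endpoint \cite{KT}. Let $\I[F](t)=\int_0^tS(t-t')F(t')dt'$ and $W(I)=L^{\frac{2(d+2)}{d-2}}(I\times\R^d)$.

Call $(q,\rho)$ \emph{critical} if $p+1\le q<\infty$ and $\frac2q+\frac d\rho=\frac{d-2}2$. The exponents of $W$ and those in Theorem \ref{THM:var} are critical. To a critical pair we associate the admissible pair $(a,r)$ given by
\begin{equation}\label{ar}
1-\tfrac2a=\tfrac{p-1}q,\qquad 1-\tfrac2r=\tfrac{p-1}\rho.
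\end{equation}
Note that $2<a\le q$ and $2<r\le\rho$.

\begin{lemma}\label{LEM:diff}
Let $(q,\rho)$ be critical, and let $u_1,u_2\in C(I;L^2)\cap L^q(I;L^\rho)$ solve \eqref{NLS}. For $t_0\in I$,
\[
\|u_1-u_2\|_{L^\infty L^2}+\|\N(u_1)-\N(u_2)\|_{L^{a'}L^{r'}}\le C\|u_1(t_0)-u_2(t_0)\|_{L^2},
\]
where $C$ depends only on the norms $\|u_j\|_{L^qL^\rho}$.
\end{lemma}

\begin{proof}
By interpolation, $u_j\in L^a_{\rm loc}L^r$. By \eqref{ar},
\[
\|\N(u_1)-\N(u_2)\|_{L^{a'}L^{r'}}\les\max_j\|u_j\|_{L^qL^\rho}^{p-1}\|u_1-u_2\|_{L^aL^r}.
\]
Split $I$ into intervals on which the $L^qL^\rho$-norms are small and apply the Strichartz estimates.
\end{proof}

\begin{lemma}\label{LEM:pert}
Let $I$ be compact, and let $v\in C(I;H^1)\cap W(I)$, with $\nb v\in L^{2(d+2)/d}_{t,x}$, solve $i\dt v+\Delta v=\N(v)+e$. Suppose that
\[
|I|+\|v\|_{L^\infty H^1}+\|\nb e\|_{L^2L^2+L^2L^{2d/(d+2)}}\le B.
\]
Then each admissible norm of $\nb v$ and each critical norm of $v$ on $I$ is bounded by a constant depending only on $B$ and the exponents.
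\end{lemma}

\begin{proof}
We use two known results.
\begin{itemize}
\item[(a)] \cite{CKSTT,RV,V}: For $H^1$ data, the defocusing equation has a global solution, conserving mass and energy, with $\|u\|_{W(\R)}\le L(\|u(0)\|_{\dot H^1})$ for a non-decreasing function $L$.
\item[(b)] \cite{TV}, \cite[Theorem 3.8]{KV}: Given $B$ and $L'$, there is $\varepsilon(B,L')>0$ with the following property. If, on an interval $I'\ni t_0$, we have $\|v\|_{L^\infty\dot H^1}\le B$, $\|v\|_W\le L'$, and $\|\nb e\|_{L^1L^2+L^2L^{2d/(d+2)}}\le\varepsilon$, then the solution $u$ with $u(t_0)=v(t_0)$ satisfies $\|u-v\|_{W(I')}\le1$.
\end{itemize}
Split $I$ into $C(B)$ intervals on which the last hypothesis holds with $\varepsilon(B,L(B)+2)$. On each of them, (a), (b), and a continuity argument give $\|v\|_W\le L(B)+1$. Subdivide further so that $\|v\|_W$ is small. The Strichartz estimates then bound $\nb v$, and Sobolev's inequality bounds the critical norms.
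\end{proof}

\begin{lemma}[Mass flux]\label{LEM:flux}
Let $v\in L^\infty([0,\tau];H^1)$ solve $i\dt v+\Delta v=F\in L^1(L^2+L^{\frac{2d}{d+2}})$ with $v(0)=0$. For a Lipschitz function $\chi:\R^d\to[0,1]$, set
\[
\Sr(t)=\int_0^t\!\!\int\chi|\nb\chi||v||\nb v|+\chi^2|\Im(\cj vF)|\,dxdt'.
\]
Then $\|\chi v(t)\|_{L^2}^2\les\Sr(t)$. Moreover, for $n\ne0$,
\[
\int_0^\tau\!\!\int w_{n,k}\chi^2|v|^2dxdt\les|n|^{-1}\Sr(\tau)+|n|^{-2}\|\nb v\|_{L^2_{t,x}}^2.
\]
\end{lemma}

\begin{proof}
We have $\dt|v|^2=-2\nb\cdot\Im(\cj v\nb v)+2\Im(\cj vF)$. Integration against $\chi^2$ gives the first bound. For the second, let $\xi=\frac n{|n|}\cdot(x-k-2nt)$ and integrate against $\chi^2(\frac\pi2+\arctan\xi)\ge0$. Since $\dt\xi=-2|n|$ and $v(0)=0$,
\[
2|n|\iint\jb\xi^{-2}\chi^2|v|^2\le2\iint\jb\xi^{-2}\chi^2|v||\nb v|+C\Sr(\tau).
\]
Conclude by Young's inequality and $w_{n,k}\le\jb\xi^{-2}$.
\end{proof}

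\section{Nonlinear estimates}\label{SEC:nonlin}

In Sections \ref{SEC:nonlin}--\ref{SEC:GWP}, we fix $d\ge4$, $s_*<\sigma<s$, $T\in\mathbb N$, and an $\omega$ for which \eqref{packet} holds. Implicit constants may depend on these choices, but not on the parameters $J,N,n,k,R,\tau$ below. By \eqref{packet},
\begin{equation}\label{zN}
\|z_N\|_{L^\infty L^r}+N^{-1}\|\nb z_N\|_{L^\infty L^r}\les N^{-\sigma},\qquad2\le r\le\infty.
\end{equation}

For dyadic $J$, let $f=\sum_{N\le J}z_N$. Let $u$ be the $H^1$-solution of \eqref{NLS} with $u(0)=f(0)$, and assume that it exists on $[0,\tau]\subset[0,T]$. Space-time norms are taken over $[0,\tau]\times\R^d$. Set $v=u-f$, $U=|v|+|f|$, and
\[
A(t)=1+\|v(t)\|_{H^1}^2+\|v(t)\|_{L^{p+1}}^{p+1},\qquad\A=\A(\tau)=\sup_{0\le t\le\tau}A(t).
\]
Mass conservation gives $\|v(t)\|_{L^2}\les1$. Since $2(p-1)\le p+1$, \eqref{zN} gives
\begin{equation}\label{triv}
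\|U^{p-1}\nb z_N(t)\|_{L^2}^2\les N^2A(t).
\end{equation}

\begin{proposition}\label{PROP:key}
If $d=4$, assume that the equation is defocusing. With $\delta=\frac12(\sigma-s_*)$, we have
\[
\|U^{p-1}\nb z_N\|_{L^2_{t,x}}\les N^{-\delta}\A^{1/2}.
\]
\end{proposition}

\begin{proof}
For $d\ge5$ the sign plays no role, so we write the $+$ sign throughout. The case $N=1$ follows from \eqref{triv}. For $N\ge2$, fix $n\in\Lambda_N$ and $k\in\Z^d$, and write $w=w_{n,k}$. By \eqref{packet}, it suffices to prove
\begin{equation}\label{goal}
\iint w\,U^{2(p-1)}dxdt\les N^{2s_*-2}(\log N)\,\A.
\end{equation}

We first introduce the majorant
\[
b(x)=\sum_M\Big(\sum_{m\in\Lambda_M}\sum_{l\in\Z^d}c_{m,l}\sup_{t\in[0,T]}w_{m,l}(t,x)\Big)^{1/2},
\]
where $M$ is dyadic. We have $\int\sup_tw_{m,l}\,dx\les M$ and $\sigma>\frac12$. Hence
\begin{equation}\label{b}
\sum_M|z_M|\le b,\qquad b\in L^2\cap L^\infty,\qquad b(x)\les b(x')\ \text{ for }|x-x'|\les1.
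\end{equation}
Since $\int_0^Tw\,dt\les N^{-1}$, we have $\iint wb^2\les N^{-1}$. Also $|\Im(\cj v\N(u))|=|\Im(\cj f\N(u))|\le U^{p+1}$, so Lemma \ref{LEM:flux} with $\chi=1$ yields
\begin{equation}\label{mass}
\iint wU^2\les N^{-1}\A.
\end{equation}

\medskip\noindent$\bullet$ {\bf Case 1:} $d\ge6$.
Here $p-1\le1$ and $\iint w\les1$. By H\"older's inequality and \eqref{mass}, the left side of \eqref{goal} is $\les(N^{-1}\A)^{p-1}$. This proves \eqref{goal}, because $p-1=2-2s_*$.

\medskip
For $d=4,5$, we have $|f|^{2(p-1)}\les b^2$, so we may replace $U$ by $|v|$ in \eqref{goal}. For dyadic $R\ge1$, tile $\R^d$ by cubes $Q$ of side $R$. Let $B_R$ be the union of those with $\int_Qb^2>R^{-1}$. There are $O(R)$ such cubes, and by \eqref{b},
\begin{equation}\label{small}
b\les R^{-1/2}\quad\text{outside }B_R.
\end{equation}
Choose a smooth $\chi_R:\R^d\to[0,1]$ that vanishes within distance $R$ of $B_R$, equals $1$ at distance at least $3R$ from $B_R$, and satisfies $|\nb^j\chi_R|\les R^{-j}$ for $j\le3$. The set $\{\chi_R<1\}$ is covered by $O(R)$ balls of radius $O(R)$. The center of $w$ crosses each of them in time $O(R/N)$, and $w$ decays away from its center. Thus
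\begin{equation}\label{bad}
\int_0^T\sup_{x:\,\chi_R(x)<1}w(t,x)\,dt\les\frac{R^2}N.
\end{equation}

\medskip\noindent$\bullet$ {\bf Case 2:} $d=5$, so that $p=\frac73$.
Fix $R\le N^{1/2}$ and write $\chi=\chi_R$.

\smallskip\noindent\underline{Step 1: A corrector.}
Let $\wt\chi=\min(1,\operatorname{dist}(\cdot,B_R))$, which equals $1$ on the support of $\chi$. Let $f_1=\sum_{M\le\min(R,J)}z_M$. By \eqref{zN} and \eqref{small},
\begin{equation}\label{c1}
\|\wt\chi(\N(f)-\N(f_1))\|_{L^2_{t,x}}\les R^{-2/3}R^{-1/2}\le R^{-1}.
\end{equation}
For $m\in\Lambda_M$ with $M\le R$, we have $\int_0^Tw_{m,l}\,dt\les M^{-1}\jb{(x-l)/R}^{-d-1}$. Summing over the cubes outside $B_R$ gives $\iint_{B_R^c}w_{m,l}b^2\les(MR)^{-1}$. By \eqref{packet} and \eqref{small},
\[
\iint_{B_R^c}b^{8/3}|\nb z_M|^2\les R^{-1/3}M^{2-2\sigma}(MR)^{-1}=R^{-4/3}M^{1-2\sigma}.
\]
Together with $\|\N(f_1)\|_{L^2(B_R^c)}\les R^{-2/3}$, this shows that
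\begin{equation}\label{c2}
\|\wt\chi\N(f_1)\|_{L^2H^1}\les R^{-2/3}.
\end{equation}
Let $P_{\le L}$ be a smooth cutoff to frequencies $|\xi|\les L$, where $L=R^{1/3}$. Set
\[
h=P_{\le L}(\wt\chi\N(f_1)),\qquad y=-i\I[h].
\]
From \eqref{c1} and \eqref{c2},
\begin{equation}\label{c3}
\|\chi(\N(f)-h)\|_{L^2_{t,x}}\les R^{-1}+L^{-1}R^{-2/3}\les R^{-1}.
\end{equation}
The Strichartz estimates give $\|y\|_{L^\infty H^1}+\|y\|_{L^2W^{1,10/3}}\les R^{-2/3}$. By Bernstein's inequality,
\begin{equation}\label{c4}
\|y\|_{L^\infty H^3}\les L^2R^{-2/3}=1,\qquad\|y\|_{L^2L^\infty}\les L^{1/2}R^{-2/3}=R^{-1/2}.
\end{equation}
In particular, $|y|\les1$.

\smallskip\noindent\underline{Step 2: Localization of the mass.}
Put $\wt v=\wt v_R=v-y$ and $g=f+y$. Then $\wt v(0)=0$, $\|\wt v\|_{H^1}^2+\|\wt v\|_{L^{10/3}}^{10/3}\les\A$, and
\[
i\dt\wt v+\Delta\wt v=F:=\N(\wt v+g)-h.
\]
We have $\Im(\cj{\wt v}\N(\wt v))=0$ and $|\N(\wt v+g)-\N(\wt v)-\N(g)|\les|g||\wt v|^{4/3}+|g|^{4/3}|\wt v|$. Hence
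\[
|\Im(\cj{\wt v}F)|\les|g||\wt v|^{7/3}+|g|^{4/3}|\wt v|^2+|\wt v||\N(g)-h|.
\]
On the support of $\chi$, we have $|f|+|g|\les\beta(t):=R^{-1/2}+\|y(t)\|_{L^\infty}$. By \eqref{c4}, $\beta\les1$ and $\|\beta\|_{L^2_t}\les R^{-1/2}$. Let $\zeta(t)=\|\chi(\N(g)-h)\|_{L^2}$. By \eqref{c3},
\[
\|\zeta\|_{L^1_t}\les\|\beta^{4/3}\|_{L^1_t}\|y\|_{L^\infty L^2}+R^{-1}\les R^{-1}.
\]
H\"older's inequality gives $\int\chi^2|\wt v|^{7/3}\les\|\chi\wt v\|_{L^2}^{3/2}\A^{1/4}$. Let $\Sr$ be the quantity of Lemma \ref{LEM:flux} for $\wt v$. Since $\|\chi\wt v\|_{L^2}^2\les\Sr$, we obtain
\[
\Sr'\les(R^{-1}\A^{1/2}+\zeta)\Sr^{1/2}+\beta\A^{1/4}\Sr^{3/4}+\Sr.
\]
As $\Sr$ is non-decreasing, Gronwall's inequality yields
\[
\Sr(\tau)\les R^{-1}\A^{1/2}\Sr(\tau)^{1/2}+R^{-1/2}\A^{1/4}\Sr(\tau)^{3/4},
\]
that is, $\Sr(\tau)\les R^{-2}\A$. Since $R^2\le N$, Lemma \ref{LEM:flux} now gives
\begin{equation}\label{c5}
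\iint w\chi_R^2|\wt v_R|^2\les N^{-1}R^{-2}\A.
\end{equation}

\smallskip\noindent\underline{Step 3: Summation.}
Let $R_0$ be the largest dyadic number not exceeding $N^{1/2}$. Then $\R^5$ is covered by the $O(\log N)$ sets
\[
\{\chi_1<1\},\qquad D_R=\{\chi_R=1,\ \chi_{2R}<1\}\quad(R<R_0),\qquad D_{R_0}=\{\chi_{R_0}=1\}.
\]
By \eqref{bad}, the first contributes $O(N^{-1}\A)$ to $\iint w|v|^{8/3}$. On $D_R$ we use $|v|^{8/3}\les|v|^2+|\wt v_R|^{8/3}$, which holds because $|y|\les1$. The term $|v|^2$ is handled by \eqref{mass}. For the other term, note that
\[
\iint_{D_R}w|\wt v_R|^{10/3}\les R^2N^{-1}\A.
\]
This follows from \eqref{bad} if $R<R_0$, and is trivial if $R=R_0$. By \eqref{c5} and the Cauchy--Schwarz inequality,
\[
\iint_{D_R}w|\wt v_R|^{8/3}\les(N^{-1}R^{-2}\A)^{1/2}(R^2N^{-1}\A)^{1/2}=N^{-1}\A.
\]
This proves \eqref{goal} with $s_*=\frac12$.

\medskip\noindent$\bullet$ {\bf Case 3:} $d=4$, so that $p=3$.
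Here $u$ is smooth by persistence of regularity. Write $\chi=\chi_R$, $e=\N(u)-\N(v)$, and $Y=\|\chi e\|_{L^2_{t,x}}$. Lemma \ref{LEM:flux} gives
\begin{equation}\label{m1}
\|\chi v\|_{L^\infty L^2}\les R^{-1}\A^{1/2}+Y.
\end{equation}
Let $\nu$ be a unit vector. Let $\Phi$ be a real function, bounded together with its derivatives up to order three, such that $\nb\Phi=\mu\nu+O(R^{-1})$ with $\mu\ge0$. With $\Psi=\chi^2\Phi$, the momentum identity for $i\dt v+\Delta v=|v|^2v+e$ reads
\begin{align*}
\frac d{dt}\int\Psi\Im(\cj v\partial_\nu v)
&=2\int\nb\Psi\cdot\Re(\nb\cj v\,\partial_\nu v)+\frac12\int\partial_\nu\Psi\,|v|^4\\
&\quad-\frac12\int\partial_\nu\Delta\Psi\,|v|^2+\Re\int\cj e\,(2\Psi\partial_\nu v+v\partial_\nu\Psi).
\end{align*}
We have $\nb\Psi=\chi^2\mu\nu+O(R^{-1})$, $|\partial_\nu\Delta\Psi|\les\chi^2+R^{-1}$, and $|\Psi|+|\nb\Psi|\les\chi$. Integrate in time, drop the non-negative term $2\int\chi^2\mu|\partial_\nu v|^2$, and use \eqref{m1}. This gives
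\begin{equation}\label{m2}
\iint\chi^2\mu|v|^4\les R^{-1}\A+Y\A^{1/2}.
\end{equation}

We apply \eqref{m2} twice. First take $\nu=e_1$ and
\[
\Phi(x)=R\int_{B_R^c}b(x')^2\arctan(x_1-x_1')\,\theta\Big(\frac{x-x'}R\Big)dx',
\]
where $0\le\theta\in C_c^\infty$ equals $1$ on the unit ball. The integral meets $O(1)$ cubes outside $B_R$, so $\Phi$ satisfies the hypotheses with
\[
\mu(x)=R\int_{B_R^c}b(x')^2\jb{x_1-x_1'}^{-2}\theta\Big(\frac{x-x'}R\Big)dx'.
\]
By \eqref{b}, $\mu\gtrsim Rb^2$ on the support of $\chi$. Since $|e|\les b|v|^2+b^3$, \eqref{small} and \eqref{m2} give
\[
Y^2\les R^{-1}(R^{-1}\A+Y\A^{1/2})+R^{-2},\qquad\text{so that}\qquad Y\les R^{-1}\A^{1/2}.
\]
Next take $\nu\perp n$ and $\Phi=\arctan(\nu\cdot(x-k))$. Then $\mu=\jb{\nu\cdot(x-k)}^{-2}\ge w$. By \eqref{m2} and \eqref{bad},
\[
\iint w|v|^4\les\Big(\frac1R+\frac{R^2}N\Big)\A.
\]
The choice $R\sim N^{1/3}$ proves \eqref{goal} with $s_*=\frac56$.
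\end{proof}

\section{Proof of Theorem \ref{THM:LWP}}\label{SEC:LWP}

We now display the dependence on $J$ when needed. Set
\[
X_J(\tau)=\|\nb v_J\|_{L^\infty L^2}+\|\nb v_J\|_{L^{2(d+2)/d}_{t,x}}+\|v_J\|_{W([0,\tau])}.
\]
Then $\A\les1+X_J^{p+1}$. We have $|\nb\N(u_J)|\les U^{p-1}|\nb v_J|+U^{p-1}|\nb f_J|$, and by H\"older's inequality and Proposition \ref{PROP:key},
\begin{equation}\label{grad}
\|U^{p-1}\nb v_J\|_{L^{\frac{2(d+2)}{d+4}}_{t,x}}\les(X_J+\|f_J\|_W)^{p-1}X_J,\qquad\|U^{p-1}\nb f_J\|_{L^2_{t,x}}\les\A^{1/2}.
\end{equation}

\begin{lemma}\label{LEM:limit}
Suppose that all $u_J$ exist on $[0,\tau]$ and $\sup_JX_J(\tau)<\infty$. Then \eqref{NLS} has a unique solution with data $\phi^\omega$ in $z+C([0,\tau];H^1)$.
\end{lemma}

\begin{proof}
By \eqref{zN}, the $u_J$ are bounded in $W$, and $u_J(0)\to\phi^\omega$ in $L^2$. By Lemma \ref{LEM:diff}, they converge in $C([0,\tau];L^2)$ to a solution $u$, and $\N(u_J)\to\N(u)$ in $L^{2(d+2)/(d+4)}_{t,x}$. By \eqref{grad} and weak compactness, $\nb\N(u)\in L^{2(d+2)/(d+4)}_{t,x}+L^2_{t,x}$. The Strichartz estimates then give $u-z\in C([0,\tau];H^1)$.

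Let $u,u'$ be two solutions in this class. By \eqref{zN}, both lie in $C_tL^{p+1}$. Thus $\N(u),\N(u')\in L^\infty L^{2d/(d+2)}$, and $u-u'\in L^2L^{2d/(d-2)}$ by the endpoint Strichartz estimate. The function $|u|^{p-1}+|u'|^{p-1}\in C_tL^{d/2}$ is the sum of a bounded function and one that is arbitrarily small in $L^\infty L^{d/2}$. Estimating $u-u'$ in $L^\infty L^2\cap L^2L^{2d/(d-2)}$ on short intervals gives $u=u'$.
\end{proof}

To prove Theorem \ref{THM:LWP}, take $T=1$. By \eqref{zN}, $\|f_J\|_{W([0,\tau])}\les\tau^\gamma$ for some $\gamma>0$. As long as $X_J(\tau)\le1$, \eqref{grad} and the Strichartz and Sobolev inequalities give
\[
X_J(\tau)\les(X_J(\tau)+\tau^\gamma)^{p-1}X_J(\tau)+\tau^{1/2}.
\]
Since $X_J$ is continuous and $X_J(0)=0$, we obtain $X_J(\tau)\les\tau^{1/2}$ for $\tau\le T_\omega$, with $T_\omega>0$ independent of $J$. An $H^1$-solution continues as long as its $W$-norm is finite \cite{CW,KV}, so all $u_J$ exist on $[0,T_\omega]$. Lemma \ref{LEM:limit} completes the proof.\qed

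\section{Almost sure global well-posedness in the defocusing case}\label{SEC:GWP}

In this section the equation is defocusing, so $u=u_J$ is global.

\subsection{Energy estimate}

\begin{proposition}\label{PROP:energy}
We have $\A(T)\les1$, uniformly in $J$.
\end{proposition}

\begin{proof}
Write $\jb{F,G}=\Re\int F\cj G\,dx$, and let $\N'$ denote the real derivative of $\N$. Put $\iota=1$ for $d=4,5$ and $\iota=0$ for $d\ge6$. With $E(v)=\frac12\|\nb v\|_{L^2}^2+\frac1{p+1}\|v\|_{L^{p+1}}^{p+1}$, define
\[
\E=E(v)+\iota\jb{\N(v),f},\qquad\wt e=\N(v+f)-\N(v)-\iota\N'(v)f.
\]
For $\iota=1$, this is the modified energy of \cite{OOP} expanded to first order in $f$. Keeping only the first order avoids a term in the increment that is quadratic in $\nb f$. We have $\E(0)=0$, and $A(t)\les\E(t)+C$ by Young's inequality.

For $d\ge6$, $\N'$ is H\"older continuous of order $p-1\le1$. For $d=4,5$, $\N''$ is H\"older continuous of order $p-2\le1$. In both cases,
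\begin{equation}\label{e1}
|\nb\wt e|\les|f|^{p-1}|\nb v|+U^{p-1}|\nb f|,\qquad|\wt e|\les|f|^{1+\iota}U^{p-1-\iota}.
\end{equation}
Since $|f|\les\min(1,U)$ and $2p-1-\iota\le p+1$, it follows that $|\wt e|U^p\les U^2+U^{p+1}$.

The energy $E(u)$ is conserved. The gradient of $\E-E(v+f)$ with respect to $v$ is $\Delta f-\wt e$, which belongs to $H^1$ by \eqref{e1} and the smoothness of $f$. As $v\in C_tH^1\cap C^1_tH^{-1}$, the chain rule is justified by mollifying $v$ in $x$. It gives
\[
\dt\E=-\jb{\wt e,\,i\Delta v-i\N(u)}+\iota\jb{\N(v),\,i\Delta f}.
\]
Integrating by parts once in each term with a Laplacian and using \eqref{e1}, we obtain
\[
|\dt\E|\les A(t)+\|U^{p-1}\nb f(t)\|_{L^2}^2.
\]
Now use \eqref{triv} for $N\le N_0$ and Proposition \ref{PROP:key} for $N>N_0$. For all $\tau\le T$,
\[
\A(\tau)\le C(N_0)\Big(1+\int_0^\tau\A(t)\,dt\Big)+CN_0^{-2\delta}\A(\tau).
\]
Since $\A(\tau)$ is finite, the last term is absorbed for large $N_0$. Gronwall's inequality finishes the proof.
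\end{proof}

\subsection{Proof of Theorem \ref{THM:GWP}}
The function $v=v_J$ solves $i\dt v+\Delta v=\N(v)+e$ with $e=\N(v+f)-\N(v)$, and
\[
|\nb e|\les U^{p-1}|\nb f|+|f|^{p-1}|\nb v|+\iota|f||v|^{p-2}|\nb v|.
\]
By Propositions \ref{PROP:key} and \ref{PROP:energy}, the first two terms are bounded in $L^2([0,T]\times\R^d)$. For $d=4,5$, the $L^{2d/(d+2)}$-norm of the third is at most
\[
\|f\|_{L^{2d/(d-4)}}\|v\|_{L^{p+1}}^{p-2}\|\nb v\|_{L^2}\les1.
\]
Lemma \ref{LEM:pert} gives $\sup_JX_J(T)<\infty$, and Lemma \ref{LEM:limit} gives a unique solution on $[0,T]$. Almost surely, this holds for every $T\in\mathbb N$.\qed

\section{Non-existence of a finite energy nonlinear part}\label{SEC:sharp}

We prove Theorem \ref{THM:sharp}. The threshold there equals $\frac1p$ for $d\le6$ and $1-\frac{p-1}2$ for $d\ge6$. Choose $\sigma>\max(s,0)$ below it. When $d\ge7$, take $\sigma>\frac12$ and choose $\kappa$ such that
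\begin{equation}\label{kappa}
\tfrac12<\kappa<\sigma,\qquad2\kappa<1+\tfrac{p-1}2,\qquad\sigma<1-\kappa(p-1).
\end{equation}

\subsection{The data}
Let $\varphi$ be a Schwartz function with $\widehat\varphi$ supported in $\{|\xi|\le\frac12\}$ and $\widehat\varphi(0)\ne0$. Let $K_0=0$, $K_1=4$, and $K_{j+1}=2^{K_j}$ for $j\ge1$. Writing $x=(x_1,x')$, define
\[
\phi=\phi^{(0)}+\sum_{j\ge1}K_j^{-\sigma}e^{iK_jx_1}\varphi,\qquad
\phi^{(0)}(x)=\mathbf 1_{d\ge7}\int_\R\varphi(y,x')\jb{x_1-y}^{-\kappa}dy.
\]
Then $\phi\in H^s$, and $x\phi\in L^2$ if $d\le6$. Let $\varphi_j=\sum_{|m|_\infty\le1}g_{K_je_1+m}\psi(D-m)\varphi$. We have $z=\sum_{j\ge0}z^{(j)}$, where
\begin{align*}
z^{(0)}&=\mathbf 1_{d\ge7}\int_\R(S(t)\varphi_0)(y,x')\jb{x_1-y}^{-\kappa}dy,\\
z^{(j)}&=K_j^{-\sigma}e^{i(K_jx_1-K_j^2t)}(S(t)\varphi_j)(x-2K_jte_1),\qquad j\ge1.
\end{align*}
The $\varphi_j$ are independent and identically distributed in a finite-dimensional space of Schwartz functions, and $\widehat{\varphi_j}(0)=g_{K_je_1}\widehat\varphi(0)$. Hence the following hold almost surely: $\widehat{\varphi_0}(0)\ne0$; $\|\varphi_j\|_{L^2}\les j$ for $j\ge1$; and a subsequence $\varphi_k$ converges to some $\varphi_\infty\ne0$.

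Fix such an $\omega$. Below, $k\to\infty$ along this subsequence and $K=K_k$. On bounded time intervals, $z\in L^\infty(L^2\cap L^\infty)$ and $|z^{(0)}|+|\nb z^{(0)}|\les\jb{x_1}^{-\kappa}\jb{x'}^{-d}$.

\subsection{An upper bound}
Suppose that $u=z+v$ is a solution with $v\in L^\infty([0,T];H^1)$. Let $\delta F=F(\cdot+\pi K^{-1}e_1)-F$. This translation reverses the sign of $e^{iKx_1}$. By the growth of $K_j$,
\begin{equation}\label{s1}
\delta u=-2z^{(k)}+\mathcal R,\qquad\|\mathcal R\|_{L^\infty L^2}\les K^{-1}\log K.
\end{equation}
Indeed, $\delta v$, $\delta z^{(0)}$, $\delta z^{(k)}+2z^{(k)}$, and $\sum_{j>k}\delta z^{(j)}$ are $O(K^{-1})$ in $L^2$, while the terms with $1\le j<k$ contribute $O(K^{-1}K_{k-1})$. Duhamel's formula gives
\[
\Big|\int_0^T\!\!\int\delta\N(u)\,\cj{z^{(k)}}\,dxdt\Big|=\Big|\int\delta v(T)\,\cj{z^{(k)}(T)}\,dx\Big|\les K^{-1-\sigma}.
\]
The real linear map $\N'(\zeta)$ is symmetric, with eigenvalues $|\zeta|^{p-1}$ and $p|\zeta|^{p-1}$. Thus $\delta\N(u)=\mathcal L\,\delta u$, where $\mathcal L=\int_0^1\N'(u+\theta\delta u)\,d\theta$ is symmetric with both eigenvalues comparable to $V=(|u|+|\delta u|)^{p-1}$. Since $V$ is bounded in $L^\infty L^{d/2}$ and $\|z^{(k)}\|_{L^\infty L^{2d/(d-4)}}\les K^{-\sigma}$, \eqref{s1} yields
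\[
\iint V|z^{(k)}|^2\les K^{-1-\sigma}+\iint V|z^{(k)}||\mathcal R|\les K^{-1-\sigma}\log K.
\]
Writing $F^\sharp(t,x)=F(t,x+2Kte_1)$, we have shown that
\begin{equation}\label{s2}
\int_0^T\!\!\int V^\sharp\,|S(t)\varphi_k|^2dxdt\les K^{\sigma-1}\log K.
\end{equation}

\subsection{A lower bound}
$\bullet$ {\bf Case 1:} $d\le6$.
By \eqref{s1}, $K^\sigma|\delta u|^\sharp\to2|S(t)\varphi_\infty|$ in $L^2_{t,x}$. By Fatou's lemma, along a further subsequence the left side of \eqref{s2} is $\gtrsim K^{-\sigma(p-1)}$. This contradicts $\sigma p<1$.

\medskip\noindent$\bullet$ {\bf Case 2:} $d\ge7$.
Let $Q=[\frac T2,T]\times\{|x|\le1\}$. We claim that
\begin{equation}\label{s3}
K^\kappa u^\sharp\longrightarrow(2t)^{-\kappa}Z(t,x')\quad\text{in }L^2(Q),\qquad Z(t,x')=\int_\R(S(t)\varphi_0)(y,x')\,dy.
\end{equation}
By dominated convergence, $K^\kappa(z^{(0)})^\sharp$ has this limit. On $H=\{x_1\ge KT/2\}$, the packets with $1\le j<k$ are $O(K^{-1})$ by their rapid decay. So $\|z-z^{(0)}\|_{L^\infty L^r(H)}\les K^{-\sigma}$ for $2\le r\le\infty$, and $K^\kappa(z-z^{(0)})^\sharp\to0$ on $Q$.

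It remains to treat $v$. Apply Lemma \ref{LEM:flux} with $n=Ke_1$ and the weight $w_{n,0}$. Take a cutoff $\chi(x_1)$ supported in $H$, equal to $1$ for $x_1\ge\frac34KT$, with $|\nb\chi|\les K^{-1}$. For $r=\frac2{2-p}$,
\[
\int\chi^2|\Im(\cj v\N(u))|\le\|z\|_{L^r(H)}\|u\|_{L^2}^p\les K^{-\kappa+\frac1r}+K^{-\sigma}\les K^{-\frac{p-1}2}.
\]
Therefore $\|v^\sharp\|_{L^2(Q)}^2\les K^{-1-\frac{p-1}2}=o(K^{-2\kappa})$ by \eqref{kappa}. This proves \eqref{s3}.

For each $t$, the functions $Z(t,\cdot)$ and $S(t)\varphi_\infty$ are non-zero and have compactly supported Fourier transforms. So they are non-zero almost everywhere. By \eqref{s3} and Fatou's lemma, along a subsequence the left side of \eqref{s2} is $\gtrsim K^{-\kappa(p-1)}$. This contradicts the last condition in \eqref{kappa}, and Theorem \ref{THM:sharp} follows.\qed

\section{Global existence and scattering for data of finite variance}\label{SEC:var}

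We prove Theorem \ref{THM:var}. With $(a,r)$ as in \eqref{ar}, we have $\frac dr=\frac d\rho+s$, and hence $W^{s,r}\subset L^\rho$.

\subsection{Local theory}
The dispersive estimate gives $\|S(t)\|_{L^{r'}\to L^r}\les|t|^{-1+\frac{p-1}q}$. By the Hardy--Littlewood--Sobolev inequality, $\I$ maps $L^{q/p}L^{r'}$ to $L^qL^r$. With the fractional chain rule \cite{ChW}, we obtain
\begin{align*}
\|\I[\N(u)]\|_{L^qW^{s,r}}&\les\|u\|_{L^qL^\rho}^{p-1}\|u\|_{L^qW^{s,r}},\\
\|\I[\N(u_1)-\N(u_2)]\|_{L^qL^r}&\les\max_j\|u_j\|_{L^qL^\rho}^{p-1}\|u_1-u_2\|_{L^qL^r}.
\end{align*}
Fix a small $\eta>0$. By Lemma \ref{LEM:prob}, there is almost surely $t_0>0$ with $\|z\|_{L^q([0,t_0];W^{s,r})}\le\eta$. Then $u\mapsto z-i\I[\N(u)]$ is a contraction on the ball of radius $2\eta$ in $L^q([0,t_0];W^{s,r})$, which is complete in the $L^qL^r$-metric. Since $a\le q$, the fixed point satisfies $\N(u)\in L^{a'}L^{r'}$, so $u\in C([0,t_0];L^2)$.

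We have $\mathbb E\|x\phi^\omega\|_{L^2}^2\les\sum_n\|x\phi_n\|_{L^2}^2\les\|\jb x\phi\|_{L^2}^2$, so $x\phi^\omega\in L^2$ almost surely. The operator
\[
\Gamma=x+2it\nb=S(t)xS(-t)=2it\,e^{i|x|^2/4t}\,\nb\,e^{-i|x|^2/4t}
\]
satisfies $|\Gamma\N(u)|\les|u|^{p-1}|\Gamma u|$. The Picard iterates therefore obey
\[
\|\Gamma u^{(j+1)}\|_{L^aL^r}\les\|x\phi^\omega\|_{L^2}+\eta^{p-1}\|\Gamma u^{(j)}\|_{L^aL^r}.
\]
Hence $\Gamma u\in L^aL^r$, and the Strichartz estimates give $\Gamma u\in C([0,t_0];L^2)$.

\subsection{Global theory}
For $t\ge t_0$, put $\tau=-1/t$ and
\[
u(t,x)=t^{1-\frac d2}e^{i|x|^2/4t}\,\wt u(\tau,x/t).
\]
The defocusing equation becomes
\begin{equation}\label{damp}
i\partial_\tau\wt u+\Delta\wt u=\N(\wt u)+\frac i\tau\wt u,\qquad\tau_0:=-\frac1{t_0}\le\tau<0,
\end{equation}
and $\wt u(\tau_0)\in H^1$ because $u(t_0),\Gamma u(t_0)\in L^2$. The last term in \eqref{damp} is a linear damping. The usual $H^1$ theory \cite{CW,KV} therefore gives a maximal solution on some $[\tau_0,\tau^*)$, whose $W$-norm is infinite if $\tau^*<0$. Its mass decreases, and
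\[
\partial_\tau E(\wt u)=\frac1\tau\Big(\|\nb\wt u\|_{L^2}^2+\|\wt u\|_{L^{p+1}}^{p+1}\Big)\le\frac2\tau E(\wt u).
\]
Thus $\|\nb\wt u(\tau)\|_{L^2}\les|\tau|$. Lemma \ref{LEM:pert}, with $e=i\wt u/\tau$, applies uniformly on compact subintervals of $[\tau_0,\tau^*)$. We conclude that $\tau^*=0$ and $\wt u\in L^q([\tau_0,0);L^\rho)$.

The transformation preserves the $L^qL^\rho$-norm. Undoing it extends $u$ to a solution in $C([0,\infty);L^2)\cap L^q([0,\infty);L^\rho)$, which is unique by Lemma \ref{LEM:diff}. The same lemma with $u_2=0$ gives $\N(u)\in L^{a'}L^{r'}$, so $S(-t)u(t)$ converges in $L^2$. Applied to $u$ and its translates, it gives
\[
\sup_{t\ge0}\|u(t,\cdot+h)-u(t)\|_{L^2}\les\|\phi^\omega(\cdot+h)-\phi^\omega\|_{L^2}.
\]
Finally, $\|F\|_{\dot H^s}^2=c\int\|F(\cdot+h)-F\|_{L^2}^2|h|^{-d-2s}dh$. By dominated convergence, both the continuity of $u$ and the convergence of $S(-t)u(t)$ hold in $H^s$.\qed

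\end{document}
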